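# The Magnetization Jump in Hysteresis at Weak Disorder: A Proof for Tilted Walls in Three and Higher Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the driven zero-temperature random-field Ising model on $\mathbb Z^d$, $d\ge3$, with nearest-neighbor couplings and Gaussian fields. The spins on one side of a plane, slightly tilted against the lattice, are flipped in advance. We prove that at every sufficiently weak disorder the magnetization curve is discontinuous, with a jump arbitrarily close to the maximal value 2. In large finite samples, a single avalanche flips a positive fraction of the spins. At strong disorder the curve is continuous. This establishes the disorder-induced change from continuous to discontinuous hysteresis for these boundary conditions.

## I. Introduction

A disordered magnet in a slowly rising field reverses through avalanches. If the disorder is strong, they stay small and the magnetization curve is continuous. If it is weak, one avalanche is expected to sweep a finite fraction of the sample. Perković, Dahmen and Sethna [1] simulated this change in the random-field Ising model in three, four and five dimensions, and measured its location and exponents.

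The discontinuous regime can be derived in mean-field theory [2] and on the Bethe lattice [3]. On $\mathbb Z^d$, the closest rigorous work is that of Ding, Yang and Zhuang [4]. They show that, as the disorder tends to zero, most spins stay down below the field $c_d=2\sqrt d/(1+\sqrt d)$. For $d=2,3$ they also show that most spins are up above it. This does not distinguish a jump from a steep continuous rise, and they leave open whether a macroscopic avalanche occurs.

Here we prove a true jump at fixed positive disorder, for every $d\ge3$, when the sample contains a tilted wall of pre-flipped spins. Spins may flip anywhere, so all nucleation is included. To our knowledge this is the first proof of a jump for the Gaussian nearest-neighbor model on $\mathbb Z^d$. The proof needs the tilted wall, and the question of [4] for the fully periodic system remains open.

Simulations of a single driven wall indicate compact growth at weak disorder [5], and walls oblique to the lattice have been simulated too [6]. Rigorous results on depinning such as [7] assume an interface without overhangs. Our main difficulty is that a pinned wall may have overhangs and pores, through which a sparse cluster might leak and spread. We show that every pinned wall can be sealed.

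We use the connection with bootstrap percolation [8], in the polluted form [9] identified in [4]. Blocking surfaces with obstacles at their corners appear in [4,10], and we build ours by the path duality of [11]. The hierarchy of bad sites and the construction in Lemma 3 follow Balister, Bollobás, Morris and Smith [12]. The main new steps are Lemma 2 and Proposition 6. Everything needed is proved below.

## II. The Model

Each site $x\in\mathbb Z^d$ has a spin $s_x=\pm1$ and an independent centered Gaussian field $h_x$ of standard deviation $R$. The external field $H$ rises from $-\infty$. A down spin flips once $\sum_{y\sim x}s_y+H+h_x\ge0$, that is, once it has

$$\theta_x=\min\{k\ge0:\ 2k-2d+H+h_x\ge0\}$$

up neighbors.

A set $S$ *holds* a site $x\in S$ if fewer than $\theta_x$ neighbors of $x$ lie outside $S$. It is *stable* if it holds all its sites. Unions and connected components of stable sets are stable, and stability persists when $H$ is lowered.

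No spin of an initially down stable set can be the first in that set to flip. Conversely, the spins that stay down form a stable set. So the down spins form the largest stable set avoiding the pre-flipped spins.

The magnetization with no pre-flipped spins is

$$M_-(H)=1-2\,\mathbb P(0\text{ lies in a stable set}).$$

With up spins on the boundary of a box that grows to infinity, it is

$$M_+(H)=1-2\,\mathbb P(0\text{ lies in a finite stable set}).$$

Now pre-flip the half-space $\{n\cdot x\le0\}$. The mean of $s_x$ is a monotone function of the *height* $n\cdot x$. Its limit $M_n(H)$ at infinite height is the magnetization per spin.

We call $n$ *admissible* if its components are positive and

$$(\min_i n_i)^d<\mu_d\prod_i n_i, \tag{1}$$

where $\mu_d>0$, fixed below, depends only on $d$. For example, $(1,\dots,1,K)$ is admissible for all large $K$.

**Theorem 1.** *Let $d\ge3$, let $n$ be admissible, and let $\varepsilon>0$. For every sufficiently small $R>0$ there is a field $H_n$ such that*

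$$M_n(H)=M_-(H)\le-1+\varepsilon\quad (H<H_n),$$
$$M_n(H)=M_+(H)\ge1-\varepsilon\quad (H>H_n).$$

*Moreover $H_n\to c_d$ as $R\to0$. For $R\ge4d^2$, $M_n$ is continuous.*

For finite samples, let $n$ be a primitive integer vector and $\Lambda=\mathbb Z^d\cap n^\perp$. Put $\Omega_N=\{0<n\cdot x\le aN\}/N\Lambda$. This sample has periodic sides. Spins are fixed up below it and fixed down above it.

**Theorem 2.** *Let $d\ge3$, let $n$ be admissible, and let $\varepsilon>0$. Fix a sufficiently large integer $a$ and a sufficiently small $R>0$. Then for every $\beta\in(0,1)$,*

$$\liminf_{N\to\infty}\mathbb P\big(\text{one avalanche flips at least }(\beta-\varepsilon)|\Omega_N|\text{ spins}\big)\ge1-\beta .$$

## III. Scaling

### A. Parameters

Inequalities between vectors are componentwise, $\mathbf 1=(1,\dots,1)$, and $B(x,r)$ is a Euclidean ball. Constants $c,C$ never depend on $R$, $H$ or the level $k$ below. We omit integer parts.

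Call $x$ *weak* if $\theta_x\le d-1$, and an *obstacle* if $\theta_x\ge d+1$. Set

$$p=\mathbb P(h\ge2-H),\qquad q=\mathbb P(h<-H),\qquad \ell=1/p,\qquad\lambda=q\ell^d .$$

For a vector $u$ with all $|u_i|\ge1$, let $K_u=\{y:u\cdot y\ge|y|/4\}$. Scale $n$ so that all $n_i\ge1$. Let $\mathcal N$ consist of $\mathbf 1$ and the $d$ vectors $\mathbf 1-(d+1)e_j$. These are the outward normals of a simplex, and each has at most one negative component.

The proof of (G5) below supplies a number $\lambda(u)$ depending only on $u$. Define

$$\lambda_2=\max_{u\in\mathcal N}\lambda(u),\qquad\lambda_1=\max\{2\lambda_2,\lambda(n)\},\qquad\mu_d=2^{-2d-2}/\lambda_2 .$$

Since $\lambda$ decreases with $H$, the values $\lambda_1,\lambda_2$ define fields $H_1<H_2$. Gaussian tails give

$$\log\lambda=\frac{d(2-H)^2-H^2}{2R^2}+O(\log(1/R)),$$

so both fields tend to $c_d$. Until Section IV D we take $H\in[H_1,H_2]$. All estimates are uniform in this window.

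The directions in which a wall cannot be pinned include the open cone

$$G_\lambda=\Big\{u:\ 2^{2d+2}\lambda|u_i|^{d-1}<\prod_{j\ne i}|u_j|\ \text{ for some }i\Big\}.$$

**For $d\ge3$, $G_\lambda$ is connected.** For fixed $i$ and fixed signs of the other coordinates, the corresponding part is connected and contains both signs of $u_i$. The parts for $i$ and $j$ meet in every orthant: take $|u_i|=|u_j|=t$ small and the other moduli equal to 1, and use $t^{d-1}\ll t$. So each sign can be changed in turn.

Let $\mathcal U=\{u>0:\sum u_i=1,\ \prod u_i\ge\eta\}$. On its relative boundary,

$$(\min u_i)^d/\eta\le d\min u_i\le d(d\eta)^{1/(d-1)}.$$

Fix $\eta$ so small that $\partial\mathcal U\subset G_{\lambda_1}$ and $n/\sum n_i$ is interior to $\mathcal U$.

Choose a compact connected $\Gamma\subset G_{\lambda_1}$ containing $\pm\partial\mathcal U$. At $H=H_2$, enlarge it within $G_{\lambda_2}$ to contain $n$, as (1) permits. Let $\Gamma_k$ be the closed neighborhood of $\Gamma$ of radius $\gamma(1+\frac1{k+1})$. Here $\gamma<1$ is small enough that $\Gamma_0$ stays in the same cone.

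### B. The smallest scale

With $\alpha=1/(10d)$, define the increasing lengths

$$\ell_1=\ell\log^{\alpha}\ell,\quad \ell_2=\ell\log^{2\alpha}\ell,\quad \ell_3=(d+1)\ell\log\ell,\quad\rho_0=\ell\log^2\ell,\quad r_0=\ell\log^3\ell .$$

A site $x$ is *0-good* if (G1)–(G3) hold in $B(x,5r_0)$ and (G4)–(G5) hold at $x$.

**(G1)** All thresholds lie in $\{d-1,d,d+1\}$. Any two obstacles differ by more than $\sqrt\ell$ in every coordinate.

**(G2)** Every axis-parallel segment of length $\ell_3$ contains a weak site. So does every such segment of length $\ell_1$ starting at an obstacle.

**(G3)** For each site $z$ and direction $i$, every interval of length $\sqrt\ell$ within distance $\ell$ of $z_i$ contains a *clean level* $m$. To define this, project each obstacle of $B(z,2\ell_2)$ onto the hyperplanes $y_i=m$ and $y_i=m+1$. The level is clean if the segments of length $4\ell_2$ from these points, in the directions $e_j$ with $j\ne i$, contain no weak site.

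**(G4)** Suppose $S\ni x$ holds all its sites in $B(x,\rho_0)$. Then for each $u\in\Gamma_0$ there is $y\in S\cap B(x,\rho_0)$ with $u\cdot(y-x)\le-\delta_0\rho_0$.

**(G5)** For each $u\in\mathcal N$, and also for $u=n$ if $H=H_1$, there is a set $Z_{x,u}$ with $x\in Z_{x,u}\subset B(x,C\ell_1)$. Each of its sites is either held by it or lies, together with all its neighbors, in $x+K_u$.

These conditions involve only thresholds in $B(x,10r_0)$.

**Lemma 1.** *For suitable constants $\delta_0\in(0,1)$ and $C$, the probability $b_0$ that $B(0,r_0)$ contains a 0-bad site tends to zero as $R\to0$.*

*Proof.* **(G1), (G2).** Since $H\to c_d<2$, a threshold outside $\{d-1,d,d+1\}$ has probability at most $q\ell^{-c}$. Up to powers of $\log\ell$, the expected numbers of the four kinds of violation are at most $\ell^{-c}$, $\ell^{-1/2}$, $\ell^{-1}$ and $\exp(-\log^\alpha\ell)$.

**(G3).** By a Chernoff bound, with high probability every relevant ball of radius $2\ell_2$ has at most $\log^{3d\alpha}\ell$ obstacles. Condition on the obstacles. The segments for one level contain $o(\ell\sqrt{\log\ell})$ sites, so that level is clean with probability at least $\exp(-\sqrt{\log\ell})$. Even levels are independent. An interval therefore fails with probability at most $\exp(-\ell^{1/3})$, and a union bound applies.

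**(G4).** By compactness it suffices to treat one $u$, with some margin $\delta(u)>0$. Take $x=0$. After permuting and reflecting coordinates, choose $w>0$ with

$$w_j=u_j\ (j\ge2),\qquad w_1\ge2|u_1|,\qquad 2^{d+3}\lambda w_1^{d-1}<\prod_{j\ge2}w_j .$$

For an obstacle $s$, let $g(s)$ be the distance to the next weak site in direction $e_1$. A *chain* is a sequence of obstacles on distinct $e_1$-lines with $s^{k+1}\le s^k+g(s^k)e_1$. Give a chain from $s$ to $s'$ the weight $\exp(p\,w\cdot(s'-s)/2w_1)$. Distinct lines are independent, so each further link multiplies the expected total weight by at most

$$\mathbb E[e^{pg/2}]\;q\sum_{z\ge0}e^{-p\,w\cdot z/2w_1}=(1+o(1))\frac{2^{d+1}\lambda w_1^{d-1}}{\prod_{j\ge2}w_j}<\frac12 .$$

By Markov's inequality, with high probability every chain starting in $B(0,10r_0)$ satisfies

$$w\cdot(s'-s)\le w_1\ell_3. \tag{2}$$

The same holds with the first coordinate reflected.

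Now walk in $S$ from 0. Whenever a *lateral step* $-e_j$, $j\ge2$, stays in $S$, take it. Otherwise move along the current $e_1$-line, starting in the direction of the hyperplane $y_1=0$ (either direction if on it). If the next site is outside $S$, reverse direction.

A site of $S$ with no lateral step has at least $d-1$ outside neighbors, so it is not weak. A reversal can occur only at an obstacle. By (G1) the walk can then continue backward, and it meets no second obstacle on that line. By (G2) it finds a lateral step within distance $\ell_3$.

Let $y$ be the site reached by a lateral step, and put $\Delta=-\sum_{j\ge2}w_jy_j$. We claim that

$$w_1|y_1|\le\Delta+3w_1\ell_3. \tag{3}$$

Suppose $y_1>0$, the other case being symmetric. Let $y^0$ begin the current run of lateral arrivals with positive first coordinate. Then $y^0_1\le\ell_3$. The obstacles at which the walk reverses between $y^0$ and $y$ form a chain. Apart from the runs following these reversals, all steps are negative. Hence (2) and (G2) give $w\cdot(y-y^0)\le2w_1\ell_3$, which proves (3).

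Stop when $\Delta$ first exceeds $c\rho_0$, with $c$ small. By (3) the walk has stayed in $B(0,\rho_0)$, and $u\cdot y\le-\Delta/2+C\ell_3\le-c\rho_0/3$.

**(G5).** By reflection take $u>0$. The function $f(y)=u\cdot y-|y|/2$ is superadditive, and $f(e_i)>0$. Choose an integer $\kappa$ with $f(\kappa e_i-\mathbf 1)\ge1$ for all $i$.

Tile the lattice by cubes of side $\ell/(\kappa+1)$. Index them by $v\in\mathbb Z^d$, with $x$ in cube 0. A cube is *open* if it contains an obstacle $o_v$ whose $d$ segments $o_v+[1,\ell]e_i$ contain no weak site.

As $R\to0$, the number of such obstacles in a cube is asymptotically Poisson with mean $\lambda e^{-d}(\kappa+1)^{-d}$. So the probability $\pi$ of a closed cube is as small as we wish once $\lambda\ge\lambda(u)$. The range of dependence between cubes is bounded. Cubes farther than $\rho_0$ from $x$ will not affect the final set, and we count them as open.

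Put $t=\log^\alpha\ell$. Let $W$ be the set of cubes reachable from $\{f<-t\}$ by two kinds of step:

- $v\to v-\kappa e_i+\mathbf 1$, always allowed;
- $v\to v+\mathbf 1$, allowed if $v+\mathbf 1$ is closed.

A self-avoiding path to $-\mathbf 1$, with $D$ steps of the first kind and $U$ of the second, has $CU-D\ge t/2$. For given $U$ there are at most $e^{CU}$ such paths, each allowed with probability at most $\pi^{cU}$. Thus $\mathbb P(-\mathbf 1\in W)\le e^{-ct}$ for small $\pi$. This beats the polylogarithmic number of choices for the cube of $x$.

Let $Z$ be the union of the orthants $o_v+\mathbb Z_+^d$ over open $v\notin W$. Starting from any $v\notin W$, steps of $-\mathbf 1$ eventually enter $W$, and the last cube before entry is open. So every $v\notin W$ dominates an open cube outside $W$. Applied to $-\mathbf 1$, this gives $x\in Z$.

If $v\notin W$, then $v+\kappa e_i-\mathbf 1\notin W$. Hence each edge of each orthant enters the interior of another within distance $\ell$. A site with at least $d-1$ neighbors outside $Z$ is therefore either an apex, which is an obstacle, or a non-weak site with exactly $d-1$ such neighbors. By (G1), $Z$ holds all its sites near $x$.

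Finally, $f(y-x)\ge-C\ell_1$ on $Z$. For $C'$ large, sites of $Z$ near the sphere of radius $C'\ell_1$ lie with their neighbors in $x+K_u$. Take $Z_{x,u}=Z\cap B(x,C'\ell_1)$. ∎

### C. Larger scales

Fix a large constant $A$, before taking $R$ small, and define

$$\rho_{k+1}=A^{(k+1)^2}r_k,\quad\delta_{k+1}=\frac{\delta_kr_k}{2\rho_{k+1}},\quad s_k=\frac{A\rho_{k+1}}{\delta_{k+1}},\quad r_{k+1}=A(k+1)^4s_k .$$

Also put $s_{-1}=A\rho_0/\delta_0$. Then $r_k\ge\rho_k/\delta_k$ and $r_{k+1}/r_k\le e^{C(k+1)^3}$.

A site $x$ is *$(k+1)$-bad* if $B(x,9r_{k+1})$ contains two $k$-bad sites more than $30r_k$ apart. By induction, $k$-badness depends only on thresholds within distance $10r_k$.

Let $b_k$ be the probability that $B(0,r_k)$ contains a $k$-bad site. Independence gives $b_{k+1}\le C(r_{k+1}/r_k)^{2d}b_k^2$. Therefore

$$b_k\le(Cb_0)^{2^k},\qquad\sum_k\mathbb P\big(B(0,r_{k+1})\text{ contains a }k\text{-bad site}\big)\xrightarrow[R\to0]{}0. \tag{4}$$

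Call $x$ *regular* if, for every $k$, there is no $k$-bad site in $B(x,s_k)$.

**Lemma 2 (descent).** *Let $S$ be connected and stable, with diameter at least $\rho_k$ if $k\ge1$. Let $x\in S$ be $k$-good and let $u\in\Gamma_k$. Then some $y\in S\cap B(x,\rho_k)$ has $u\cdot(y-x)\le-\delta_k\rho_k$.*

*Proof.* The case $k=0$ is (G4). To pass from $k$ to $k+1$, take $x=0$.

If $B(0,r_k)$ has no $k$-bad site, apply the hypothesis $\lfloor r_k/\rho_k\rfloor$ times. The total descent is at least $\delta_kr_k/2=\delta_{k+1}\rho_{k+1}$.

Otherwise all $k$-bad sites of $B(0,\rho_{k+1})$ lie in $B(0,31r_k)$. Suppose the conclusion fails. With $E=Cr_k$ and $r=\rho_{k+1}$, we then have

$$S\cap B(0,r)\subset\{z:u\cdot z\ge-E\}. \tag{5}$$

We will rotate this supporting plane. Let $\sigma=\gamma/[13(k+1)(k+2)]$. We claim that if (5) holds for some $u\in\Gamma_{k+1}$ and $E/\sigma<r\le\rho_{k+1}$, then it holds with radius $r/4$ for every $u'$ with $|u'-u|\le\sigma$.

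Minimize

$$F(z)=u'\cdot z+\frac{8\sigma}r\,(|z|-r/4)_+^2$$

over $S\cap B(0,r)$. We have $F(0)=0$, whereas (5) gives $F\ge\sigma r-E>0$ when $|z|\ge3r/4$. So the minimizer $z^*$ has $|z^*|<3r/4$.

Also $|\nabla F(z^*)-u|\le13\sigma$, so this gradient lies in $\Gamma_k$. If $z^*$ were $k$-good, descent would lower $F$ by at least $\delta_k\rho_k-8\sigma\rho_k^2/r>0$. Thus $z^*$ is $k$-bad. It follows that $|z^*|\le31r_k$ and $F(z^*)\ge-E$, which proves the claim.

Since $\Gamma$ is compact and connected, each $v\in\Gamma$ can be reached from $u$ within $\Gamma_{k+1}$ in at most $m=C(k+1)^2$ such steps. For $A$ large, every radius used exceeds $E/\sigma$. Hence

$$S\cap B(0,4^{-m}\rho_{k+1})\subset\bigcap_{v\in\Gamma}\{z:v\cdot z\ge-E\}\subset B(0,CE).$$

For $A$ large, this contradicts the connectedness and diameter of $S$. ∎

### D. Enclosing the bad sites

A *$k$-defect* is a $k$-bad site that is $(k+1)$-good. Two $k$-defects are either within $30r_k$ of each other or more than $9r_{k+1}$ apart. Choose one *center* in each resulting cluster.

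By (4), almost surely every $k$-bad site is a defect of some level $k'\ge k$. Consequently the balls $B(c,2s_k)$, over all centers of all levels, cover the $r_0$-neighborhood of the irregular sites.

**Lemma 3.** *Almost surely there is a set $P\subset\mathbb Z^d$ with these properties.*

1. *Every site within distance $r_0$ of $P$ is regular.*
2. *Each $b\in P$ has a vector $u(b)\in\mathcal N$ such that $P$ contains all sites of $(b+K_{u(b)})\cap B(b,r_0)$.*
3. *The complement of $P$ is covered by balls of radius $w_k=C(k+1)^2s_k$ about the level-$k$ centers, with $C$ independent of $A$.*
4. *If no level-$k$ center lies within $r_{k+1}$ of $x$ for any $k\ge k_0$, the component of $x$ in $\mathbb Z^d\setminus P$ has diameter at most $r_{k_0}$.*

*Proof.* We cover the balls $B(c,2s_k)$ by *holes* of the form $\{y:\phi_u(y)<0\text{ for all }u\in\mathcal N\}$. Work downward from a finite level $K$, and treat each level-$k$ center $c$ as follows.

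If $c$ is farther than $C_1s_k$ from all existing holes, create a simplex with $\phi_u(y)=u\cdot(y-c)-3|u|s_k$. Choose $C_1$ so that it lies in $B(c,(C_1-1)s_k)$.

Otherwise take a hole within that distance, and subtract from each of its functions the bump

$$\Big(C_2s_k-\frac{|y-c|}{8(k+1)^2}\Big)_+ .$$

For $C_2$ large, the enlarged hole contains $B(c,2s_k)$.

Either change is confined to $B(c,w_k)$, and $w_k\le r_{k+1}/100$. Bumps of one level thus have disjoint supports. The sum of all bumps in any $\phi_u$ is Lipschitz with constant less than $1/4$.

A hole created at level $k$ starts at distance at least $s_k$ from the others. Later steps reduce that distance by at most $4\sum_{i<k}w_i\le r_k$. So holes stay more than $2r_0$ apart, and this hole's diameter stays below $r_{k+1}$.

A site $b$ outside all holes is within $r_0$ of at most one of them. For that hole some $\phi_u(b)\ge0$, and the Lipschitz bound gives $\phi_u\ge0$ on $b+K_u$.

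Let $P$ be a subsequential pointwise limit, as $K\to\infty$, of the complements of the holes. All four properties follow. ∎

By (G5) and property 2, the set

$$Z=\bigcup_{b\in P}Z_{b,u(b)}$$

is stable and contains $P$.

## IV. The Results

### A. Pinned sets

A *pinned set* is an infinite connected stable set on which the height is bounded below. Its *hull* is $\hat S=S+\mathbb Z_+^d$. Write $\psi(y)=\max_{u\in\mathcal U}u\cdot y$.

**Lemma 4.** *Almost surely:*

*(a) No regular site belongs to a finite stable set.*

*(b) If $S$ is pinned and $x\notin\hat S$ is regular, then $\psi(y-x)\ge-C\rho_0$ for all $y\in S$.*

*(c) Pinned sets exist at $H_1$ and do not exist at $H_2$.*

*Proof.* (a) Take the component containing the regular site. Let $k\ge0$ be least such that its diameter is at most $s_k$. All its sites are $k$-good. Lemma 2, applied at a minimizer of $u\cdot y$, gives a contradiction.

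(b) The direction of $n$ is interior to $\mathcal U$, so $\{\psi(y-x)\le0\}$ has bounded intersection with any half-space $\{n\cdot y\ge-T\}$. If (b) fails, $\psi(\cdot-x)$ therefore has a minimizer $y\in S$, with $r=|y-x|>s_{-1}$.

The vector $y-x$ has a positive coordinate because $x\notin\hat S$. It has a negative coordinate because $\psi(y-x)<0$. So its angle with the line $\mathbb R\mathbf 1$ is bounded below. Since $\partial\mathcal U$ is smooth with positive curvature, near $y-x$ the gradient of $\psi$ lies in $\partial\mathcal U$ and its Hessian is at most $C/r$.

Choose $k$ with $s_{k-1}<r\le s_k$. Then $y$ is $k$-good. Lemma 2 lowers $\psi$ by at least $\delta_k\rho_k-C\rho_k^2/r$, which is positive for $A$ large. This is a contradiction.

(c) At $H_2$, suppose $S$ is pinned, and choose a regular $x$ far below it. Repeat the last argument with $n\cdot(y-x)+\gamma|y-x|$ in place of $\psi(y-x)$. Its gradient lies in every $\Gamma_k$, so we get the same contradiction.

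At $H_1$, repeat Lemma 3 with one extra initial hole, given by the single function $\phi_n(y)=n\cdot y$. Since (G5) now includes $u=n$, the resulting $Z$ is stable and its height is bounded below. It contains every site of nonnegative height outside the balls in property 3. Such sites exist by (4) and ergodicity, and they are regular. By (a), their components in $Z$ are infinite. ∎

### B. The shape of a pinned wall

Fix a pinned set $S$. Its *corners* are its minimal elements. Since $n>0$, every site of $\hat S$ dominates a corner. A *surface site* is a site $z\in\hat S$ with $z-e_i\notin\hat S$ for some $i$.

**Lemma 5.** *Let $z$ be a surface site within $r_0/2$ of $P$, and let $s\le z$ be any corner. Then $s$ is an obstacle. For every $j$ we have $z_j-s_j<\ell_1$, and the segment from $s$ to $s+(z_j-s_j+1)e_j$ lies in $S$. In particular, if $z$ has at least $d-1$ neighbors outside $\hat S$, then $z\in S$.*

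*Proof.* Lemma 4(b), applied at $z-e_i\notin\hat S$, gives

$$-C\rho_0\le\psi(s-z+e_i)\le1-c|z-s|.$$

Thus $|z-s|\le C\rho_0$, and (G1)–(G2) apply near $s$. All $d$ lower neighbors of $s$ are outside $S$. So $\theta_s=d+1$, and all its upper neighbors are in $S$.

Fix $j$. Let $t\ge1$ be least such that $y=s+te_j-e_i\in\hat S$ for some $i\ne j$. A site of $S$ strictly between $s$ and $s+te_j$ has $d-1$ lateral neighbors outside $S$, so it is not weak. By (G1) it is not an obstacle either, so its successor lies in $S$. By induction and (G2), $t\le\ell_1$ and the whole segment lies in $S$.

By minimality of $t$, $y$ is a surface site. As above, a corner $s'\le y$ is a nearby obstacle, and $s'\ne s$. By (G1), $s'_i<s_i$ for every $i\ne j$. If $z_j\ge s_j+t$, then $z-e_j\ge s$ and $z-e_i\ge s'$ for all $i\ne j$. This is impossible for a surface site, so $z_j-s_j<t$.

Finally, $z-e_i\notin\hat S$ forces $z_i=s_i$. If this holds for $d-1$ indices, $z$ lies on one of the segments. ∎

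### C. Sealing the wall

Lemma 5 puts the edges of the hull in $S$, but its faces may be missing from $S$. We fill them in using thin plates whose vertices rest on those edges.

**Proposition 6.** *For every pinned set $S$ there is a stable set $X$ with $\hat S\cap P\subset X\subset\hat S$.*

*Proof.* Fix $b\in P$ and a surface site $z\in Z_{b,u(b)}$. Let $j$ be the index of the negative component of $u(b)$. If there is none, omit all clauses involving $j$ below.

By (G3), choose clean levels

$$m_i\in[z_i-1-\sqrt\ell,\ z_i-1]\quad(i\ne j),\qquad m_j\in[z_j,\ z_j+\sqrt\ell].$$

The orthant $O=\{x:x_i\ge m_i\ (i\ne j),\ x_j\le m_j\}$ contains $z$. We cover the faces of $\hat S\cap O$ by plates, working inside $B(z,\ell_2)$.

*Plates.* Let $y$ be a surface site within $\ell_2+C\ell_1$ of $z$, with $y_i=m_i$. For a corner $s\le y$, define

$$\Pi_i(y)=\{x:\ x_i\in\{m_i,m_i+1\},\ x_l\ge s_l\ (l\ne i)\}\subset\hat S .$$

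Its two vertices lie in $S$, by Lemma 5. The other sites on its edges have $d-1$ outside neighbors, and in $B(z,\ell_2)$ they are not weak, by (G3). Its remaining sites have at most $d-2$ outside neighbors. So the plate holds each of its sites in that ball that is not in $S$.

*Side faces.* Let $x\in\hat S\cap O$ have $x_i=m_i$, where $i\ne j$. Define $x'$ by $x'_l=m_l$ for $l\ne j$ and $x'_j=\min(x_j,z_j-1)$. Then $x'\le z-\mathbf 1$, so $x'\notin\hat S$.

A decreasing path from $x$ to $x'$ thus contains a surface site $y\in O$, and $x\in\Pi_i(y)$. Add this plate, cut off to $x_j\le m_j$. Its sites satisfy $x_l\ge z_l-2\ell_1$ for $l\ne j$.

*The top face.* Define $z^*$ by $z^*_j=m_j$ and $z^*_l=z_l-2\ell_1$ for $l\ne j$. We claim that $z^*\notin\hat S$.

Otherwise, lowering its $j$th coordinate gives $y\in\hat S$ with $y-e_j\notin\hat S$ and $z_j\le y_j\le m_j$. A corner $s\le y$ has $s_j=y_j$. Consider the site with $j$th coordinate $y_j$ and other coordinates $z_l-1$. It dominates $s$ but is too far from $s$ to be a surface site, by Lemma 5. Lowering its $j$th coordinate until it is about to leave $\hat S$ produces a second corner, with $j$th coordinate in $[z_j,y_j)$. These two obstacles violate (G1), which proves the claim.

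Now take any $x\in\hat S$ with $x_j=m_j$ and $x\ge z^*$. A decreasing path to $z^*$ contains a surface site $y$ with $x\in\Pi_j(y)$. Add these plates uncut. They cover the top face of $\hat S\cap O$ and the cut ends of all side plates.

*The patch.* Let $Y_{b,z}$ be the union of $\hat S\cap O$ and these plates, intersected with $B(z,\ell_2)$. Consider a site of $Y_{b,z}\setminus S$ with all its neighbors in that ball. There are three cases.

- It lies in a top plate, which holds it.
- It lies in a side plate below the cut, and that plate holds it.
- It lies in $\hat S\cap O$ off the faces of $O$. All its missing neighbors are then outside $\hat S$. By Lemma 5 there are at most $d-2$ of them, so it is held.

*The stable set.* Put

$$X=S\cup(Z\cap\hat S)\cup\bigcup_{b,z}Y_{b,z}.$$

Sites of $S$ are held by $S$. Non-surface sites of $Z\cap\hat S$ are held because $Z$ is stable. Every surface site of $Z$ belongs to a patch.

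It remains to treat sites of a patch next to the boundary of its ball. They lie at distance about $\ell_2$ from $b$. They also lie within $C\ell_1$ of the orthant at $b$ with the signs of $u=u(b)$, on which $u\cdot(y-b)\ge|y-b|$.

Since $\ell_1\ll\ell_2\ll r_0$, these sites and their neighbors lie in $(b+K_u)\cap B(b,r_0)\subset P\subset Z$. Their missing neighbors are therefore outside $\hat S$, and Lemma 5 shows that they are held. ∎

### D. Magnetization discontinuity

*Proof of Theorem 1.* The existence of a pinned set is a translation-invariant event, so it has probability 0 or 1. It is also monotone in $H$. By Lemma 4(c) there is $H_n\in[H_1,H_2]$ such that pinned sets exist almost surely below $H_n$ and almost surely do not exist above it. In particular $H_n\to c_d$.

Let $H>H_n$. Every down component in the half-space is finite, and every finite stable set in the half-space stays down. Letting the height tend to infinity gives $M_n(H)=M_+(H)$. By Lemma 4(a) and (4), $M_+(H)\ge M_+(H_1)\ge1-\varepsilon$.

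Let $H<H_n$. Construct $S$, $P$ and $X$ at the field $\max(H,H_1)$, so that $X$ is stable at $H$. Place the wall at height $-T$. With probability tending to one as $T\to\infty$, we can choose $S$ above it. Then all of $\hat S\cap P$ stays down.

Take $x=t\mathbf 1$, and let $Q$ be its component in $\mathbb Z^d\setminus P$, empty if $x\in P$. By (4) and Lemma 3, the diameter of $Q$ is bounded in probability, uniformly in $t$. Since $\hat S$ contains an orthant, it contains $x$, $Q$ and all neighbors of $Q$ with probability tending to one as $t\to\infty$.

On that event, let $D$ and $D_-$ be the down sets with and without the wall. The outer neighbors of $Q$ lie in $\hat S\cap P\subset D$. Hence $D\cup(D_-\cap Q)$ is stable and avoids the wall. By maximality of $D$, the spin at $x$ is the same in both systems. Thus $M_n(H)=M_-(H)$.

Since $Z\supset P$ is stable, (4) and Lemma 3 give $M_-(H)\le M_-(H_2)\le-1+\varepsilon$.

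Finally, let $R\ge4d^2$. A site with $|H+h_x|>2d$ has its spin fixed by its own field. The other sites have density at most $4d/(R\sqrt{2\pi})<1/(2d)$, so they form only finite clusters. Each spin is therefore determined by finitely many thresholds, which are almost surely constant near any given $H$. It follows that $M_n=M_-$ and that this function is continuous. ∎

### E. Macroscopic avalanches

*Proof of Theorem 2.* Choose $v\in\mathbb Z^d$ with $n\cdot v=1$. Extend the fields of $\Omega_N$ periodically under $N\Lambda$ and $aNv$.

Let $K$ be largest with $r_K\le\sqrt N$. Then $K\ge c(\log N)^{1/4}$, so by (4) $b_K$ decays faster than any power of $N$. Take a grid in $[H_1,H_2]$ of spacing at most $N^{-3d}$, including the endpoints. With probability tending to one:

- no site is $K$-bad at any grid value;
- at most one threshold of the sample changes between consecutive grid values.

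On this event, every field in the window has the thresholds of a grid value, and there are no defects of level $K$ or higher. Since centers are separated, property 3 of Lemma 3 shows that $P$ omits at most a fraction

$$C\sum_k(w_k/r_{k+1})^d\le CA^{-d}<\varepsilon/2$$

of the sample, for $A$ large. The same bound supplies the regular sites needed in Lemma 4(c). So Lemmas 2–5 and Proposition 6 apply to the periodic fields throughout the window, using no level above $K$.

There is $C_0=C_0(n)$ such that the $N\Lambda$-translates of a positive orthant with apex at height $t$ cover all heights above $t+C_0N$. We need two facts.

*(i) If a pinned set has minimal height $t\ge1$, all sites of $P$ above height $t+C_0N$ are down.* This is Proposition 6, applied to that set and its translates.

*(ii) If there is no pinned set, all sites of $P$ below height $(a-C_0-2)N$ are up.*

Suppose one of them is down, and let $S$ be its down component. By Lemma 4(a) and the absence of pinned sets, $S$ must include the frozen region above height $aN$. Thus $S$ is $N\Lambda$-invariant, and $\hat S$ contains all heights above $(a-2)N$.

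Lemmas 4(b) and 5 use stability of $S$ only below its surface or within distance $r_K$ of that region. The construction of Proposition 6 therefore gives a set $X$ that holds all its unfrozen sites.

In each component of $\mathbb Z^d\setminus P$ meeting the frozen region, delete the sites of $X\setminus Z$. These components have diameter at most $r_K$, so they lie deep inside $\hat S$. Every remaining site that is frozen, or adjacent to a deleted site, belongs to $Z$ and is held by $Z\cap\hat S$. The result is a stable set of positive height containing a regular site. By Lemma 4(a) it contains a pinned set, a contradiction. This proves (ii).

Let $H^*\in(H_1,H_2]$ be the first field with no pinned set. Just before $H^*$, the minimal heights of pinned sets form a nonempty $aN$-periodic subset of $\mathbb Z$. Its law is translation invariant. It therefore meets $[1,(1-\beta)aN]$ with probability at least $1-\beta-o(1)$.

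When it does, (i) and (ii) show that all sites of $P$ between heights $(1-\beta)aN+C_0N$ and $(a-C_0-2)N$ flip at $H^*$. Only one threshold changes there, so they flip in one avalanche. For $a\ge4(C_0+1)/\varepsilon$, they make up a fraction at least $\beta-\varepsilon$ of the sample. ∎

## V. Comparison with the Numerical Results

Let $R_c(n)$ be the supremum of the disorders at which $M_n$ is discontinuous. Theorem 1 gives

$$0<R_c(n)\le4d^2\qquad(d\ge3).$$

This is consistent with the estimates $2.16$, $4.10$ and $5.96$ of [1] for periodic samples in three, four and five dimensions. Our lower bound is not explicit, and we obtain no critical exponents.

The restriction to $d\ge3$ has a geometric source. Lemma 2 rotates a supporting plane around a defect through the cone $G_\lambda$. In two dimensions, at the large values of $\lambda$ used here, that cone is disconnected.

The authors of [1] found that a pre-flipped slab leaves their results near $R_c$ unchanged. At weak disorder the boundary conditions do matter: our bounds give $M_+-M_-\ge2-2\varepsilon$ throughout $[H_1,H_2]$. For this reason the theorems do not imply a jump in $M_-$ itself. They also do not cover a wall exactly parallel to a coordinate plane.

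## VI. Summary

In every dimension $d\ge3$ and at all sufficiently weak Gaussian disorders, an admissibly tilted wall has a sharp depinning field. Below it, the wall has no effect on the bulk. Above it, only finite clusters of down spins survive. The magnetization jumps by nearly 2 at that field, and finite samples have macroscopic avalanches. At strong disorder the jump is absent. Whether the system without a wall also jumps remains open.
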